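\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\vre}{\varepsilon}
\newcommand{\Lam}{\Lambda}
\newcommand{\tp}{\mathrm{t}}
\newcommand{\df}{\overset{\mathrm{def}}{=}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
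\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\disp}{disp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Approximation constants and sphere packing]{Simultaneous approximation constants in high dimension and sphere packing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C_d$ be the supremum over $\theta\in\R^d$ of $\liminf_{q\to\infty} q\,\dist(q\theta,\Z^d)^d$, where the distance is Euclidean, and let $\omega_d$ be the volume of the unit ball. We prove that $\omega_dC_d\gg d/(\log d)^5$. The classical lower bounds, which come from number fields, are exponentially smaller. It follows that $C_d^{1/d}$ has order $\sqrt d$, and that in high dimension there is a Kronecker sequence all of whose long initial segments give sphere packings denser than the Minkowski--Hlawka bound. For an arbitrary norm we reach the Minkowski--Hlawka bound up to a factor $O(d(\log d)^3)$. The proof builds an infinite orbit in the space of lattices out of $O(\log d)$ short orbit segments, and only afterwards chooses an ellipsoid which avoids the displacement vectors of these segments.
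\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec: intro}

This paper is about the size, in high dimension, of the best constant in Dirichlet's theorem on simultaneous approximation. We first fix the notation needed to state the results. Earlier work is discussed in \S\ref{sec: prior}.

Let $\|\cdot\|$ be a norm on $\R^d$ with unit ball $\cB$. The \emph{approximation constant} of $\theta\in\R^d$ is
\[
c(\theta)\df\liminf_{q\to\infty}\ q\min_{p\in\Z^d}\|p-q\theta\|^d ,
\]
where $q$ runs over $\N$. The number $\sup_\theta c(\theta)$ is the \emph{simultaneous approximation constant} of the norm. It is the infimum of those $c$ for which $\|\theta-p/q\|^d<c\,q^{-d-1}$ has infinitely many solutions for every $\theta$. The normalized quantity
\[
\cH(\cB)\df\vol(\cB)\,\sup_{\theta\in\R^d}c(\theta)
\]
does not change when the norm is multiplied by a scalar. For the Euclidean norm we write $C_d=\sup_\theta c(\theta)$ and $\omega_d=\vol(\cB)$. Hurwitz's theorem says that $C_1=1/\sqrt5$, and Davenport and Mahler \cite{DM} proved that $C_2=2/\sqrt{23}$.

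\begin{theorem}\label{thm: euclid}
There is an absolute constant $c>0$ such that for all sufficiently large $d$,
\[
\omega_d\,C_d\ \ge\ \frac{c\,d}{(\log d)^5}.
\]
\end{theorem}

For comparison, the classical construction with number fields gives less than $0.88^d$ on the right hand side for large $d$, whichever field is used (see \S\ref{subsec: fields}). Our second result is uniform in the norm.

\begin{theorem}\label{thm: norms}
There are absolute constants $c>0$ and $d_0$ such that for every $d\ge d_0$ and every norm on $\R^d$,
\[
\cH(\cB)\ \ge\ \frac{c}{d\,(\log d)^3}.
\]
\end{theorem}

Theorem \ref{thm: euclid} determines the order of growth of the best constant $C_d^{1/d}$ in the Euclidean form of Dirichlet's theorem.

\begin{corollary}\label{cor: order}
For all sufficiently large $d$ we have $0.24\sqrt d\le C_d^{1/d}\le 0.32\sqrt d$.
\end{corollary}

\begin{remarks}
\begin{enumerate}
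\item The number $2^{-d}\omega_dC_d$ is at most the maximal density of a sphere packing in $\R^d$ (see \S\ref{subsec: packings}). So an exponential improvement of Theorem \ref{thm: euclid} would improve the Minkowski--Hlawka bound for sphere packings by an exponential factor.
\item We do not determine the limit of $C_d^{1/d}/\sqrt d$, or show that it exists. We have not tried to optimize the powers of $\log d$.
\end{enumerate}
\end{remarks}

\subsection{Outline of the method and plan of the paper}
By the Dani correspondence \cite{Dani}, the approximations of $\theta$ are encoded in a trajectory of a diagonal flow $a_t$ on the space of lattices in $\R^{d+1}$. As in Shapira and Weiss \cite{SW}, we read off the displacement vectors $q^{1/d}(p-q\theta)$ at the times when a lattice vector crosses a fixed horizontal hyperplane. We need a trajectory all of whose late displacement vectors avoid a large ball. A mean value argument does not apply directly, since the region of $\R^{d+1}$ to be avoided has infinite volume.

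We reduce to a problem of finite volume by constructing a trajectory which forever follows the same $O(\log d)$ orbit segments, each of length $O((\log d)^2)$. When segments are concatenated, the errors in the stable and unstable directions can be corrected. The errors in the direction of the group $\SL_d(\R)$, which commutes with the flow, accumulate instead. This is the usual situation for shadowing in partially hyperbolic systems, see \cite{KT}. We therefore build small prescribed jumps in $\SL_d(\R)$ into the segments, and cancel the accumulated error with commutators of these jumps. The same mechanism moves the whole configuration by any desired element of $\SL_d(\R)$. Thus the ball may be replaced by any ellipsoid of the same volume, chosen \emph{after} the segments. To choose it we use Klartag's idea \cite{Klartag} of a Gaussian perturbation of the quadratic form.

In \S\ref{sec: strengthening} we state a result about displacement vectors which involves no choice of norm and underlies both theorems. In \S\ref{sec: prior} we derive consequences and compare them with earlier results, and \S\ref{sec: prelims} collects notation and quoted facts. The jumps are chosen in \S\ref{sec: generators}. The segments are constructed in \S\ref{sec: segments} and concatenated in \S\ref{sec: concatenation}. The two theorems are deduced in \S\ref{sec: concluding}.

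\section{A strengthening: a universal set of displacement vectors}\label{sec: strengthening}

From now on $|\cdot|$ denotes the Euclidean norm and the associated operator norm, and $B(R)\subset\R^d$ is the closed Euclidean ball of radius $R$ about the origin. Implied constants are absolute, and $d$ is larger than a suitable absolute constant.

\begin{theorem}\label{thm: universal}
There are a set $\cP\subset\R^d$ and a number $T$ with $1\le T\ll d(\log d)^3$, such that:
\begin{enumerate}
\item\label{item: small} Every $x\in\cP$ satisfies $|x|\ge d^{-4}$.
\item\label{item: count} For every $R\ge d^7$ we have $\#(\cP\cap B(R))\le T\omega_dR^d$.
\item\label{item: realize} For every $h\in\SL_d(\R)$ there is $\theta\in\R^d$ with the following property. If $q$ is sufficiently large, $p\in\Z^d$, and the vector $\xi=h^{-1}q^{1/d}(p-q\theta)$ lies in $B(d^{30})$, then $\dist(\xi,\cP)\le d^{-40}$.
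\end{enumerate}
\end{theorem}

Thus, after a linear change of variables which we are free to prescribe, the displacement vectors of $\theta$ stay close to one fixed set of density $O(d(\log d)^3)$. We will use this as follows.

\begin{corollary}\label{cor: bodies}
Let $\cC$ be a symmetric convex body whose interior is disjoint from $\cP$, with $B(d^{-30})\subset\cC\subset B(d^{30})$. If $\cB=rh\cC$ for some $r>0$ and $h\in\SL_d(\R)$, then $\cH(\cB)\ge\vol(\cC)/4$.
\end{corollary}

\begin{proof}
We may assume $r=1$. Let $\theta$ be as in Theorem \ref{thm: universal}\eqref{item: realize}. Suppose $q$ is large and $q^{1/d}\|p-q\theta\|\le1-1/d$. Then $\xi\in(1-1/d)\cC$, so $\cP$ meets $\xi+d^{-10}\cC$. But this set lies in the interior of $\cC$. Hence $c(\theta)\ge(1-1/d)^d\ge1/4$.
\end{proof}

\section{Consequences, and earlier work}\label{sec: prior}

\subsection{Kronecker sequences as sphere packings}\label{subsec: packings}
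Take the Euclidean norm and let $0<c'<c(\theta)$. If $Q$ is large, then $\dist(q\theta,\Z^d)\ge(c'/Q)^{1/d}$ for all $1\le q\le Q$. So the balls of diameter $(c'/Q)^{1/d}$ centered at the points of
\begin{equation}\label{eq: kronecker}
\{\theta,2\theta,\dots,Q\theta\}+\Z^d
\end{equation}
form a packing of density $2^{-d}\omega_dc'$. Theorem \ref{thm: euclid} therefore gives:

\begin{corollary}\label{cor: kronecker}
For all large $d$ there is $\theta\in\R^d$ such that, for every sufficiently large $Q$, the set \eqref{eq: kronecker} is the set of centers of a sphere packing of density $\gg d(\log d)^{-5}\,2^{-d}$.
\end{corollary}

For a single lattice packing, the Minkowski--Hlawka theorem gives density $\gg2^{-d}$, Rogers \cite{Rogers} obtained $\gg d\,2^{-d}$, and Klartag \cite{Klartag} obtained $\gg d^2\,2^{-d}$; see also \cite{GGS}. Corollary \ref{cor: kronecker} attains Rogers' order, up to logarithms, at all small scales simultaneously.

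\begin{proof}[Proof of Corollary \ref{cor: order}]
Kabatiansky and Levenshtein \cite{KL} proved that sphere packings in $\R^d$ have density at most $2^{-(0.599+o(1))d}$. Together with Theorem \ref{thm: euclid} and the discussion above, this gives $1\le\omega_dC_d\le2^{(0.401+o(1))d}$. It remains to use $\omega_d^{-1/d}\sim\sqrt{d/(2\pi e)}$.
\end{proof}

\subsection{Critical determinants}
Davenport \cite{Davenport} showed that $1/C_d$ is the critical determinant of the star body
\begin{equation}\label{eq: star}
\{(x,y)\in\R^d\times\R: |x|^d|y|<1\},
\end{equation}
that is, the infimum of the covolumes of lattices meeting it only at the origin. This body has infinite volume, so the Minkowski--Hlawka theorem says nothing about it. By Theorem \ref{thm: euclid} its critical determinant is $O(\omega_d(\log d)^5/d)$. For the Euclidean problem in small dimensions see Nowak \cite{Nowak} and the references there.

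\subsection{Lower bounds from number fields}\label{subsec: fields}
The classical lower bounds for approximation constants go back to Furtw\"angler \cite{Furtwangler}, Davenport \cite{Davenport} and Cassels \cite{Cassels}. Later refinements for the maximum norm are surveyed in \cite{Basalov, Szekeres}. They start from a number field of degree $d+1$ with a real embedding. If its discriminant is $\Delta$, then its ring of integers is a lattice of covolume $|\Delta|^{1/2}$. By the inequality of means, the nonzero vectors of this lattice satisfy $|x|^d|y|\ge d^{d/2}$. In view of Davenport's theorem,
\begin{equation}\label{eq: classical}
C_d\ge d^{d/2}|\Delta|^{-1/2}.
\end{equation}
This is sharp for $d=1,2$, and we know of no earlier lower bound which is exponentially better in high dimension.

Odlyzko's bound \cite{Odlyzko} gives $|\Delta|^{1/d}>22.3$ for large $d$. Since $\omega_dd^{d/2}\le(2\pi e)^{d/2}$, the lower bound for $\omega_dC_d$ provided by \eqref{eq: classical} is then less than $0.88^d$. So Theorem \ref{thm: euclid} shows that \eqref{eq: classical} fails to be sharp by an exponential factor in every large dimension. Moreover, \eqref{eq: classical} gives $C_d^{1/d}\gg\sqrt d$ only when there are fields of degree $d+1$ with bounded root discriminant. Class field towers supply such fields only for special degrees.

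\section{Preliminaries}\label{sec: prelims}

\subsection{Lattices and orbit segments}
Let $n=d+1$. A \emph{lattice} will now mean a lattice of covolume one in $\R^n=\R^d\times\R$. We regard $\SL_d(\R)$ as the upper left block of $\SL_n(\R)$. For $v,f\in\R^d$ and $t\in\R$ put
\[
u(v)\df\begin{pmatrix}I&v\\0&1\end{pmatrix},\qquad
w(f)\df\begin{pmatrix}I&0\\f^\tp&1\end{pmatrix},\qquad
a_t\df\begin{pmatrix}e^tI&0\\0&e^{-dt}\end{pmatrix},
\]
and let $\Lam_\theta\df u(-\theta)\Z^n$. Every $g\in\SL_d(\R)$ commutes with $a_t$, and
\[
a_tu(v)a_{-t}=u(e^{nt}v),\qquad a_tw(f)a_{-t}=w(e^{-nt}f),\qquad gu(v)g^{-1}=u(gv).
\]

\begin{lemma}\label{lem: factor}
Let $g\in\SL_d(\R)$ and $P\in\SL_n(\R)$ satisfy $|g-I|\le1/2$ and $|P-g|\le\beta\le1/10$. Then $P=u(V)\,a_s\,g'\,w(f)$, where $g'\in\SL_d(\R)$ and
\[
|V|+|f|+d|s|+|g'-g|\ll\beta .
\]
\end{lemma}

\begin{proof}
Write $P=\left(\begin{smallmatrix}P_0&x\\y^\tp&z\end{smallmatrix}\right)$, and take $V=x/z$, $f=y/z$, $e^{-ds}=z$ and $e^sg'=P_0-xy^\tp/z$.
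\end{proof}

\begin{definition}
A lattice is \emph{$K$-tame} if neither it nor its dual lattice contains a nonzero vector of length less than $1/K$. A \emph{segment} is a pair $(L,\tau)$, where $L$ is a lattice and $\tau>0$. It is $K$-tame if $a_tL$ is $K$-tame for all $t\in[0,\tau]$. It \emph{joins $\Lam$ to $\Lam'$ with error $\beta$} if $L=\kappa\Lam$ and $a_\tau L=\kappa'\Lam'$ for some $\kappa,\kappa'\in\SL_n(\R)$ with $|\kappa-I|,|\kappa'-I|\le\beta$.
\end{definition}

If $\Lam$ is $K$-tame and $P\in\SL_n(\R)$, then $P\Lam$ is $K\max(|P|,|P^{-1}|)$-tame.

\subsection{Quoted results}
The proofs of the three theorems use the following facts.
\begin{enumerate}
\item[(A)] (Banaszczyk \cite{Banaszczyk}) The covering radius of a $K$-tame lattice is at most $nK/2$.
\item[(B)] (Ingham \cite{Ingham}) The number of primes in $[x,x+x^{2/3}]$ is asymptotic to $x^{2/3}/\log x$.
\item[(C)] (Weil \cite{Weil}) If $p$ is prime and $r,s$ are not both divisible by $p$, then $\big|\sum_{k=1}^{p-1}\exp\big(2\pi i(rk+s\bar k)/p\big)\big|\le2\sqrt p$, where $\bar k$ is the inverse of $k$ modulo $p$.
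\item[(D)] (Khatri \cite{Khatri}, \v Sid\'ak \cite{Sidak}) If $\gamma$ is a centered Gaussian measure, $\cK$ is a closed symmetric convex set and $S$ is a symmetric slab, then $\gamma(\cK\cap S)\ge\gamma(\cK)\gamma(S)$.
\item[(E)] (See \cite{DS} and \cite[Lemma 1]{LM}) Let $W$ be a standard Gaussian vector in the space of symmetric $d\times d$ matrices, with inner product $\tr(W_1W_2)$. Then $|W|\le3\sqrt d$ with probability tending to $1$. For $0<\beta<1$, the probability that $\tr W^2\le(1-\beta)d^2/2$ is at most $\exp(-\beta^2d^2/8)$.
\end{enumerate}

\section{A small set of jumps}\label{sec: generators}

We fix, for the rest of the paper,
\[
\ell\df\lceil\log_2d\rceil,\qquad \lambda\df d^{-110},\qquad \mu\df\lambda^{2\ell+1},\qquad \vre\df\mu^2 .
\]
Then $\log(1/\vre)\asymp(\log d)^2$. In particular $\vre$ is smaller than any fixed negative power of $d$.

\begin{proposition}\label{prop: generators}
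There is a set $\cG\subset\SL_d(\R)$ of cardinality $O(\log d)$, containing $I$, with the following properties. Each element of $\cG$ is upper or lower triangular and lies within $d\lambda$ of $I$. For every $g\in\SL_d(\R)$ with $|g-I|\le\lambda^5$ there are $g_1,\dots,g_m\in\cG$, with $1\le m\le1/\mu$, such that
\[
|g_1\cdots g_m-g|\le\lambda^6\qquad\text{and}\qquad|g_1\cdots g_i-I|\le d^{-100}\quad(1\le i\le m).
\]
\end{proposition}

\begin{proof}
Let $E_{ij}$ be the matrix units and $e_{ij}(s)=I+sE_{ij}$. Divide the indices into the halves $S=\{1,\dots,\lfloor d/2\rfloor\}$ and $S'=\{\lfloor d/2\rfloor+1,\dots,d\}$, and let $J=\sum_{i\in S,\,j\in S'}E_{ij}$. Consider the $4\ell$ sets $F$ obtained by taking one of the halves and prescribing one of the $\ell$ binary digits of $i-1$. Let $\Pi_F=\sum_{i\in F}E_{ii}$, and let $D_F$ be the positive multiple of $I+\lambda\Pi_F$ of determinant one. We let $\cG$ consist of
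\[
I,\qquad I\pm\lambda J,\qquad I\pm\lambda J^\tp,\qquad D_F^{\pm1}.
\]
This set is closed under inversion.

Let $U=I+\alpha$, where the entries of $\alpha$ vanish outside $S\times S'$. A product of two matrices with this support is zero, so
\begin{align*}
D_FUD_F^{-1}U^{-1}&=I+\lambda\Pi_F\alpha\qquad(F\subset S),\\
D_F^{-1}UD_FU^{-1}&=I+\lambda\alpha\Pi_F\qquad(F\subset S').
\end{align*}
Starting from $\alpha=\pm\lambda J$, we isolate one row with $\ell$ operations of the first kind, and one column with $\ell$ operations of the second kind. Each operation turns a word of length $k$ into one of length $2k+2$. The same applies to transposes. Hence, whenever $i$ and $j$ lie in different halves, $e_{ij}(\pm\mu)$ is a word in $\cG$ of length at most $3\cdot4^\ell\le12d^2$.

Now let $|g-I|\le\beta\df\lambda^5$. Gaussian elimination writes $g$ as a product of a lower unipotent, a diagonal and an upper unipotent matrix, whose entries differ from those of $I$ by $O(\beta)$. Each unipotent factor is a product of fewer than $d^2$ matrices $e_{ij}(s)$ with $s=O(\beta)$. The diagonal factor is a product of $d-1$ matrices acting as $\diag(r,1/r)$ on two consecutive coordinates, with $r=1+O(d\beta)$. We use the identities
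\begin{align*}
\diag(r,1/r)&=e_{21}(-y/r)\,e_{12}(x)\,e_{21}(y)\,e_{12}(-x/r)&&(xy=r-1),\\
e_{ij}(xy)&=e_{ik}(x)\,e_{kj}(y)\,e_{ik}(-x)\,e_{kj}(-y)&&(i,j,k\text{ distinct}),
\end{align*}
in both cases with $|x|=|y|$. They express $g$ as a product of $O(d^2)$ matrices $e_{ij}(s)$, where $i,j$ lie in different halves and $|s|\ll(d\beta)^{1/4}$. In particular $|s|\le\lambda$.

Round each $s$ towards zero to a multiple of $\mu$. This changes the product by $O(d^2\mu)$, which is less than $\lambda^6$. The result is a word in $\cG$ of length $O(d^4\lambda/\mu)$, which is less than $1/\mu$. If it is empty we use the word $I$. Any initial subword is a product of $O(d^2)$ matrices $e_{ij}(s)$ with $|s|\le\lambda$ and at most $12d^2$ elements of $\cG$. So it lies within $O(d^3\lambda)$ of $I$.
\end{proof}

\section{Orbit segments with prescribed endpoints}\label{sec: segments}

The goal of this section is to realize the jumps of Proposition \ref{prop: generators} by short tame segments.

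\begin{proposition}\label{prop: segments}
There are lattices $\Lam^{(0)},\Lam^{(1)}$ and $d^3$-tame segments $(L_g,\tau_g)$, $g\in\cG$, and $(L_*,\tau_*)$, such that:
\begin{enumerate}
\item The length $\tau$ of each segment satisfies $\log(1/\vre)\le\tau\ll(\log d)^2$.
\item The segment $(L_g,\tau_g)$ joins $\Lam^{(0)}$ to $g\Lam^{(1)}$, and $(L_*,\tau_*)$ joins $\Lam^{(1)}$ to $\Lam^{(0)}$, all with error $\vre$.
\item\label{item: start} Each $L_g$ has the form $w(f)\Lam_\theta$ for some $\theta,f\in\R^d$ with $|f|\le d$.
\end{enumerate}
\end{proposition}

Put $\eta\df\vre^2$ and $b\df\eta^{-6}$. The segments come from rational vectors. The algebraic mechanism behind \eqref{eq: leg} below is familiar from the study of rational points on expanding horospheres, see \cite{Marklof, EMSS}. We need estimates which are uniform in the dimension.

\begin{lemma}\label{lem: legs}
Let $g\in\cG$. There are $\tau$ with $e^\tau\asymp b$, a matrix $\tilde g\in\SL_d(\R)$ with $|\tilde g-g|\le\eta$, and a set $\Omega_g\subset\R^{2d}/\Z^{2d}$ of measure at most $2^{1-d}$, such that the following holds. If the class of $(v,f)\in\R^{2d}$ is not in $\Omega_g$, then there are $v',f'$ with $|v'-v|,|f'-f|\le\sqrt d\,\eta$, for which the segment $(u(v')\Z^n,\tau)$ is $20$-tame and
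\begin{equation}\label{eq: leg}
a_\tau u(v')\Z^n=\tilde g\,w(f')\Z^n .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: solutions of \eqref{eq: leg}.}
The diagonal entries of the triangular matrix $bg^{-1}$ lie in $[b/2,2b]$. By (B) we can increase each of them by $O(b^{2/3})$ to obtain distinct primes $p_1,\dots,p_d$. Round the other entries to the nearest integer. We obtain a triangular integer matrix $A$ with $|A-bg^{-1}|\ll b^{2/3}$ and squarefree determinant $N=p_1\cdots p_d$. Define $\tau$ and $\tilde g$ by
\[
e^{d\tau}=N,\qquad A=e^\tau\tilde g^{-1}.
\]
Then $e^\tau=b(1+O(b^{-1/3}))$ and $|\tilde g-g|\ll b^{-1/3}=\eta^2$.

The groups $A^{-1}\Z^d/\Z^d$ and $(A^\tp)^{-1}\Z^d/\Z^d$ are cyclic of order $N$, and $(v,f)\mapsto f^\tp Av \bmod 1$ is a perfect pairing between them. Choose generators $v_0,f_0$ which pair to $1/N$. Let $k$ be uniformly distributed in $(\Z/N\Z)^\times$, with inverse $\bar k$, and let $\nu$ be the distribution of
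\[
(v',f')=(kv_0,\bar kf_0)\in\R^{2d}/\Z^{2d}.
\]
For any representatives of such a pair, the matrix
\[
w(-f')\,\tilde g^{-1}a_\tau\,u(v')=
\begin{pmatrix}A&Av'\\-f'^{\,\tp}A&\ 1/N-f'^{\,\tp}Av'\end{pmatrix}
\]
has integer entries and determinant one. So \eqref{eq: leg} holds.

\smallskip
\emph{Step 2: most solutions are tame.}
Call $(v',f')$ \emph{good} if, for every $s\in[0,\tau]$, neither $a_{-s}w(f')\Z^n$ nor $a_{-s}w(-v')\Z^n$ has a nonzero vector shorter than $1/10$. The lattice $a_tu(v')\Z^n$ equals $\tilde g\,a_{t-\tau}w(f')\Z^n$, and its dual is $a_{-t}w(-v')\Z^n$. So a good pair gives a $20$-tame segment. We claim that a pair is good with probability at least $1-2^{-d}$.

Suppose the nonzero vector $(e^{-s}x,\,e^{ds}(f'\cdot x+j))$ is shorter than $1/10$, where $(x,j)\in\Z^n$ and $0\le s\le\tau$.Then
\begin{equation}\label{eq: bad}
0<|x|<e^\tau/10\qquad\text{and}\qquad\dist(f'\cdot x,\Z)<(10|x|)^{-d}.
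\end{equation}
Fix $x$ satisfying the first condition. It does not lie in $A\Z^d$, so $f_0\cdot x$ has order $N'>1$ in $\R/\Z$, where $N'\mid N$. The element $f'\cdot x$ is uniformly distributed among the elements of order $N'$. Hence it lies within $\beta$ of $0$ with probability at most $2\beta N'/\varphi(N')\le4\beta$. There are at most $2d(3r)^{d-1}$ integer vectors of maximum norm $r$. So the probability that \eqref{eq: bad} has a solution is at most
\[
\sum_{1\le r\le e^\tau}8d(3r)^{d-1}(10r)^{-d}\ll d\,\tau\,(3/10)^d,
\]
which is less than $2^{-d-1}$. The same argument with $A^\tp$ applies to $v'$, and the claim follows.

\smallskip
\emph{Step 3: equidistribution.}
Let $\phi$ be the probability density on $\R^{2d}/\Z^{2d}$ which is the product of $2d$ tent functions supported on $[-\eta,\eta]$. Its Fourier coefficients are $\hat\phi(\xi,\zeta)=\prod_i\psi(\xi_i)\psi(\zeta_i)$, where $\psi(j)=(\sin(\pi\eta j)/(\pi\eta j))^2$. For any $p\ge b/2$ and any integer $r$,
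\begin{equation}\label{eq: fejer}
\sum_{j\in\Z}\psi(j)=\frac1\eta,\qquad
\sum_{j\equiv r\ (p)}\psi(j)\le1+\frac1{(\eta p)^2}\le1+\eta .
\end{equation}

Decompose $v_0=\sum_ir_i/p_i$ and $f_0=\sum_ir_i'/p_i$ into primary components. Here $r_i$ and $r_i'$ are integer vectors spanning the kernels of $A$ and $A^\tp$ modulo $p_i$. By the Chinese remainder theorem and (C),
\begin{equation}\label{eq: kloosterman}
|\hat\nu(\xi,\zeta)|\le\prod_{i=1}^d\Big(4b^{-1/2}+\mathbf 1\big[\xi\cdot r_i\equiv\zeta\cdot r_i'\equiv0\bmod p_i\big]\Big).
\end{equation}
Suppose $A$ is upper triangular; the other case is symmetric. Only its $i$th diagonal entry is divisible by $p_i$. So, modulo $p_i$, the $i$th coordinate of $r_i$ is nonzero and all later coordinates vanish. The congruence $\xi\cdot r_i\equiv0$ therefore determines $\xi_i$ modulo $p_i$ from $\xi_1,\dots,\xi_{i-1}$. Likewise $\zeta\cdot r_i'\equiv0$ determines $\zeta_i$ modulo $p_i$ from $\zeta_{i+1},\dots,\zeta_d$.

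Expand the product in \eqref{eq: kloosterman}. In each term, sum successively over $\xi_d,\dots,\xi_1$ and over $\zeta_1,\dots,\zeta_d$, using \eqref{eq: fejer}. This gives
\[
\sum_{\xi,\zeta\in\Z^d}|\hat\nu(\xi,\zeta)|\,\hat\phi(\xi,\zeta)
\le\big(4b^{-1/2}\eta^{-2}+(1+\eta)^2\big)^d=(1+O(\eta))^d\le\frac32 .
\]
The zero frequency contributes $1$, so $\nu*\phi\ge1/2$ everywhere.

Let $\Omega_g$ be the set of points whose distance from every good pair, in the maximum norm, exceeds $\eta$. On $\Omega_g$, only pairs which are not good contribute to $\nu*\phi$. Integrating over $\Omega_g$ and using Step 2, we find that its measure is at most $2\cdot2^{-d}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: segments}]
The set of $(v,f)\in[-\frac12,\frac12]^{2d}$ with $|f|\ge1/4$ and $|f\cdot v|\le\eta$ has measure at least $2\eta/d$. Indeed, for fixed $f\ne0$ the variable $f\cdot v$ has a symmetric unimodal density supported in $[-d/4,d/4]$. Since $2\eta/d>(\#\cG+1)2^{1-d}$, this set contains a pair such that $(v,f)\notin\Omega_g$ for all $g\in\cG$, and $(-v,f)\notin\Omega_I$.

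Replace $v$ by its orthogonal projection to $f^\perp$, which moves it by at most $4\eta$. We now have
\[
f\cdot v=0,\qquad|v|,|f|\le\sqrt d/2 .
\]
The conclusion of Lemma \ref{lem: legs} holds, with $d\eta$ in place of $\sqrt d\,\eta$, for $(v,f)$ and each $g\in\cG$, and also for $(-v,f)$ and $g=I$. Put
\[
\Lam^{(0)}\df w(f)u(v)\Z^n,\qquad\Lam^{(1)}\df u(-v)w(f)\Z^n .
\]

Given $g\in\cG$, take $\tau_g=\tau$, $\tilde g$, $v'$, $f'$ from the lemma, and let
\[
L_g\df w(f)\,u(v'-e^{-n\tau}\tilde gv)\,\Z^n .
\]
For $0\le t\le\tau$ we have
\[
a_tL_g=w(e^{-nt}f)\,u(-e^{n(t-\tau)}\tilde gv)\cdot a_tu(v')\Z^n ,
\]
so the segment is $O(d)$-tame. By \eqref{eq: leg},
\[
a_\tau L_g=w(e^{-n\tau}f)\,\tilde g\,u(-v)\,w(f')\,\Z^n .
\]
Compare these formulas for $L_g$ and $a_\tau L_g$ with $\Lam^{(0)}$ and $g\Lam^{(1)}$. All factors and their inverses have norm at most $d$, and corresponding factors differ by $O(d\eta)$. So the segment joins $\Lam^{(0)}$ to $g\Lam^{(1)}$ with error $d^{O(1)}\eta$.

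The same construction with $(-v,f)$ and $g=I$ gives an $O(d)$-tame segment $(L',\tau_*)$ which joins $w(f)u(-v)\Z^n$ to $u(v)w(f)\Z^n$ with error $d^{O(1)}\eta$. Let $Z=I+vf^\tp$. Since $f\cdot v=0$, we have $Z\in\SL_d(\R)$, $|Z^{\pm1}|\le d$, and
\[
u(\pm v)\,w(f)=Z^{\pm1}\,w(f)\,u(\pm v).
\]
So the two lattices joined by $(L',\tau_*)$ are $Z\Lam^{(1)}$ and $Z\Lam^{(0)}$. Put $L_*\df Z^{-1}L'$. The segment $(L_*,\tau_*)$ is $O(d^2)$-tame and joins $\Lam^{(1)}$ to $\Lam^{(0)}$ with error $d^{O(1)}\eta$. Finally, $d^{O(1)}\eta\le\vre$, and the bounds on the lengths follow from $e^\tau\asymp\vre^{-12}$.
\end{proof}

\section{Concatenating the segments}\label{sec: concatenation}

\subsection{Constructing the trajectory}
We call the segments of Proposition \ref{prop: segments} the \emph{model segments}.

\begin{proposition}\label{prop: shadow}
For every $h\in\SL_d(\R)$ there is $\theta\in\R^d$ such that for every sufficiently large $t$ we can write
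\[
a_t\Lam_\theta=h\,\kappa\,a_sL ,
\]
where $(L,\tau)$ is a model segment, $0\le s\le\tau$, and $\kappa\in\SL_n(\R)$ satisfies $|\kappa-I|\ll d^{-100}$.
\end{proposition}

\begin{proof}
We use a sequence $(L_j,\tau_j)_{j\ge0}$ of model segments. For even $j$ it is the segment attached to an element $g_j\in\cG$, to be chosen in Step 2. For odd $j$ it is $(L_*,\tau_*)$, and we put $g_j=I$. Whatever the choices are, Proposition \ref{prop: segments} gives $P_j\in\SL_n(\R)$, depending only on the $j$th and $(j+1)$st segments, with
\begin{equation}\label{eq: pseudo}
a_{\tau_j}L_j=P_jL_{j+1},\qquad|P_j-g_j|\ll\vre .
\end{equation}

\smallskip
\emph{Step 1: the recursion.}
We construct $t_j\in\R$, $\theta_j,f_j\in\R^d$ and $H_j\in\SL_d(\R)$ such that
\begin{equation}\label{eq: invariant}
a_{t_j}\Lam_{\theta_j}=H_j\,w(f_j)\,L_j,\qquad|f_j|\le d .
\end{equation}
By Proposition \ref{prop: segments}\eqref{item: start} this is possible for $j=0$, with $t_0=0$ and $H_0=I$. Suppose it holds for $j$. Then $|e^{-n\tau_j}f_j|\le\vre$, so Lemma \ref{lem: factor} gives
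\[
w(e^{-n\tau_j}f_j)\,P_j=u(V_j)\,a_{s_j}\,g_j'\,w(f_{j+1}),
\]
where, with an implied constant independent of $j$,
\begin{equation}\label{eq: errors}
|V_j|+|f_{j+1}|+d|s_j|+|g_j'-g_j|\ll\vre .
\end{equation}
Applying $a_{\tau_j}$ to \eqref{eq: invariant} we get
\[
a_{t_j+\tau_j}\Lam_{\theta_j}=u(H_jV_j)\,a_{s_j}\,H_jg_j'\,w(f_{j+1})\,L_{j+1}.
\]
So \eqref{eq: invariant} holds for $j+1$ with
\[
t_{j+1}=t_j+\tau_j-s_j,\qquad H_{j+1}=H_jg_j',\qquad
\theta_{j+1}=\theta_j+e^{-n(t_j+\tau_j)}H_jV_j .
\]
Note that $H_j$ depends only on the segments with indices $0,\dots,j$. Thus for odd $j$ it is known before $g_{j+1}$ is chosen.

\smallskip
\emph{Step 2: steering.}
Since $\SL_d(\R)$ is connected, there is a sequence $h_0=I,h_1,h_2,\dots$ in $\SL_d(\R)$, eventually equal to $h$, with $|h_i^{-1}h_{i+1}-I|\le\lambda^5/4$. Take $g_0=I$. Then $H_1=I+O(\vre)$, so
\begin{equation}\label{eq: checkpoint}
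|h_i^{-1}H_j-I|\le\lambda^5/4
\end{equation}
holds for $(i,j)=(0,1)$.

Suppose \eqref{eq: checkpoint} holds for some $i$ and some odd $j$. Then $g=H_j^{-1}h_{i+1}$ satisfies $|g-I|\le\lambda^5$. Let $g_{j+1},g_{j+3},\dots,g_{j+2m-1}$ be the letters of the word which Proposition \ref{prop: generators} assigns to $g$. For $j\le k\le j+2m$ put $\Gamma_k=g_j\cdots g_{k-1}$, so that $|\Gamma_k-I|\le d^{-100}$. By \eqref{eq: errors} we have $g_k'=\Gamma_k^{-1}(I+O(\vre))\Gamma_{k+1}$ for $j\le k<j+2m$. Multiplying these relations and using $m\vre\le\mu$ gives
\[
H_j^{-1}H_k=\Gamma_k+O(\mu)\qquad(j\le k\le j+2m).
\]
In particular $H_j^{-1}H_{j+2m}=g+O(\lambda^6)$, so \eqref{eq: checkpoint} holds for $(i+1,j+2m)$. This defines all the $g_j$. The last display and \eqref{eq: checkpoint} also show that
\begin{equation}\label{eq: steered}
|h^{-1}H_k-I|\ll d^{-100}\qquad\text{for all large }k .
\end{equation}

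\smallskip
\emph{Step 3: passing to the limit.}
For $k\ge j$ we have $|H_j^{-1}H_k|\le2^{k-j}$ and $t_k+\tau_k\ge t_j+\tau_j+k-j$. So $\theta=\lim\theta_j$ exists, and
\[
e^{n(t_j+\tau_j)}\,|H_j^{-1}(\theta-\theta_j)|\le\sum_{k\ge j}(2e^{-n})^{k-j}|V_k|\ll\vre .
\]
For $0\le s\le\tau_j$, \eqref{eq: invariant} gives
\[
a_{t_j+s}\Lam_\theta=H_j\;u\big(-e^{n(t_j+s)}H_j^{-1}(\theta-\theta_j)\big)\;w(e^{-ns}f_j)\;a_sL_j .
\]
For $j\ge1$ the two middle factors are $I+O(\vre)$. The intervals $[t_j,t_j+\tau_j]$ cover $[0,\infty)$ up to gaps of length $O(\vre/d)$, and $a_r=I+O(\vre)$ when $|r|\ll\vre/d$. The proposition now follows from \eqref{eq: steered}.
\end{proof}

\subsection{Reading off the displacement vectors}
For $z=(x,y)\in\R^d\times\R$ we call $y$ the \emph{height} of $z$. If $y>0$ we put $\disp(z)\df y^{1/d}x$. This map is invariant under $a_t$ and commutes with the action of $\SL_d(\R)$.

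\begin{proof}[Proof of Theorem \ref{thm: universal}]
Let $Y=d^5$. Let $\cP$ be the set of all vectors $\disp(z)$, where $z\in a_sL$ has height in $[Y/2,2Y]$, $(L,\tau)$ is a model segment, and $0\le s\le\tau$.

We prove \eqref{item: small}. Let $t_*=10(\log d)/d$. As in \eqref{eq: pseudo}, for each model segment we have $a_\tau L=PL'$, where $L'$ begins another model segment and $|P-g|\ll\vre$ for some $g\in\cG$. For $0\le t\le t_*$ we have $a_tPa_{-t}=g+O(d^{11}\vre)$. So $a_tL$ is $2d^3$-tame for all $t\in[0,\tau+t_*]$. If $z=(x,y)$ is as in the definition of $\cP$, then $a_{t_*}z=(e^{t_*}x,d^{-10}y)$ has length at least $1/(2d^3)$ and height at most $2d^{-5}$. Hence $|\disp(z)|\ge|x|\ge d^{-4}$.

We prove \eqref{item: count}. Under the flow, the height of a vector stays in $[Y/2,2Y]$ during a time interval of length $(\log4)/d>1/d$. So in the definition of $\cP$ it suffices to use $s=\tau$ and the multiples of $1/d$ in $[0,\tau]$. This leaves $O(d(\log d)^3)$ lattices $a_sL$ in all. By (A), each has covering radius at most $d^4$.

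Let $R\ge d^7$ and $R'=R(2/Y)^{1/d}\ge R/2$. If $z=(x,y)$ has height in $[Y/2,2Y]$ and $|\disp(z)|\le R$, then $|x|\le R'$. The Voronoi cell of $z$ has volume one and lies in $B(R'+d^4)\times[-3Y,3Y]$. So each of our lattices contains at most
\[
6Y\omega_d(R'+d^4)^d\le24\,\omega_dR^d
\]
such vectors. This gives \eqref{item: count} with $T\ll d(\log d)^3$.

We prove \eqref{item: realize}, with $\theta$ as in Proposition \ref{prop: shadow}. Given $(p,q)$ with $q$ large, define $t$ by $e^{-dt}q=Y$, and let $z=h^{-1}a_t(p-q\theta,\,q)$. Then $z$ has height $Y$ and $\disp(z)=\xi$. If $|\xi|\le d^{30}$ then $|z|\le2d^{30}$. By Proposition \ref{prop: shadow}, the vector $z'=\kappa^{-1}z$ lies in $a_sL$ and satisfies $|z'-z|\ll d^{-70}$. So $\disp(z')\in\cP$, and
\[
|\disp(z')-\xi|\ll d^{-70}+d^{30}\cdot\frac{d^{-70}}{dY},
\]
which is less than $d^{-40}$.
\end{proof}

\section{Completing the proofs}\label{sec: concluding}

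By Corollary \ref{cor: bodies}, it remains to find large convex bodies which avoid $\cP$.

\subsection{A mean value inequality}
Let $m=\lfloor d/2\rfloor$. Let $D\in\SL_d(\R)$ be the diagonal matrix whose first $m$ entries are $d^{25}$, whose next $m$ entries are $d^{-25}$, and whose last entry is $1$ if $d$ is odd. Let $X=DO$, where $O\in\SO_d(\R)$ is distributed according to Haar measure. The following lemma replaces Siegel's mean value theorem.

\begin{lemma}\label{lem: mean}
For every symmetric convex body $\cC\subset B(d)$,
\[
\E\,\#(X\cP\cap\cC)\le T\vol(\cC)+d^{-d}.
\]
\end{lemma}

\begin{proof}
Let $\cN(R)=\#(\cP\cap B(R))$. Let $y$ be a uniformly random unit vector, and let $R(y)$ be the largest $R$ for which $RDy\in\cC$. The expectation in question equals $\E\,\cN(R(y))$. By Theorem \ref{thm: universal}\eqref{item: small},\eqref{item: count} it is at most
\[
T\omega_d\,\E\,R(y)^d+\cN(d^7)\,\Pr\big(R(y)\ge d^{-4}\big).
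\]
In polar coordinates, the first term equals $T\vol(D^{-1}\cC)=T\vol(\cC)$.

If $R(y)\ge d^{-4}$ then $|Dy|\le d^5$, so the first $m$ coordinates of $y$ form a vector of length at most $d^{-20}$. The cone in $B(1)$ over the set of such $y$ has volume at most $d^{-20m}\omega_m\omega_{d-m}\le d^{-20m}2^{d/2}\omega_d$. So the second term is at most $Td^{7d}\cdot2^{d/2}d^{-20m}\le d^{-d}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: norms}]
By John's theorem we can write $\cB=rh\cC$ with $r>0$ and $h\in\SL_d(\R)$, where $\vol(\cC)=1/(2T)$ and $B(R)\subset\cC\subset B(R\sqrt d)$ for some $R$. Comparing volumes gives $B(1/5)\subset\cC\subset B(d)$. By Lemma \ref{lem: mean} there is a value of $X$ for which $X\cP\cap\cC$ is empty. Corollary \ref{cor: bodies}, applied to $X^{-1}\cC$, gives $\cH(\cB)\ge1/(8T)$.
\end{proof}

\subsection{Enlarging the ellipsoid}
In the Euclidean case we gain a factor $d^2/(\log d)^2$. As in \cite{Klartag}, the gain comes from the second order term in the determinant of a perturbed quadratic form. In place of Klartag's stochastic process we take a single Gaussian step, and use (D) in the manner of Gluskin \cite{Gluskin}.

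\begin{proof}[Proof of Theorem \ref{thm: euclid}]
Define $r_0$ by $T\omega_dr_0^d=1/60$, so that $r_0\asymp\sqrt d$, and let $\cP'=r_0^{-1}X\cP$. By Lemma \ref{lem: mean},
\begin{equation}\label{eq: radial}
\E\,\#(\cP'\cap B(r))\le r^d/50\qquad(1\le r\le2).
\end{equation}
Let $M=c_1d^2/(\log d)^2$, where $c_1\in(0,1)$ is a small absolute constant chosen below. Define $\rho>0$ by $e^{\rho^2/2}=M$, and put
\[
\sigma\df\frac{2\rho}d,\qquad \alpha(x)\df\frac{1-|x|^{-2}}\sigma\quad(x\ne0).
\]
Note that $\rho^2\le4\log d$. For $0\le s\le3\sqrt d$ we have $\sigma s\le1/2$, and \eqref{eq: radial} gives
\begin{equation}\label{eq: levels}
\E\,\#\{x\in\cP':\alpha(x)\le s\}\le\frac{(1-\sigma s)^{-d/2}}{50}
\le\frac1{50}\exp\Big(\rho s+\frac{2\rho^2s^2}d\Big).
\end{equation}
In particular, with probability at least $9/10$ every $x\in\cP'$ has $\alpha(x)>1/\rho$.

Let $e^{-\Psi(s)}$ be the standard Gaussian measure of $[-s,s]$, and let
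\[
\Sigma\df\sum_{x\in\cP',\ 1/\rho<\alpha(x)\le3\sqrt d}\Psi(\alpha(x)).
\]
We have $-\Psi'(s)\ll1/s$ for $s\le1$, and $-\Psi'(s)\ll e^{-s^2/2}$ for $s\ge1$. Write $\Psi(\alpha)=-\int_\alpha^\infty\Psi'(s)\,ds$ and apply \eqref{eq: levels} with $\min(s,3\sqrt d)$ in place of $s$. This gives
\[
\E\,\Sigma\ll\rho e^\rho+\int_1^\infty\exp\Big(\rho s+\frac{2\rho^2s^2}d-\frac{s^2}2\Big)\,ds\ll e^{\rho^2/2}=M .
\]
By Markov's inequality we can fix $X$ so that $\alpha(x)>1/\rho$ for all $x\in\cP'$, and $\Sigma\le c_2M$. Here $c_2$ is an absolute constant which does not depend on $c_1$.

Let $\cK$ be the set of symmetric matrices $W$ such that
\[
|W|\le3\sqrt d,\qquad|\tr W|\le3\sqrt d,\qquad
|x^\tp Wx|\le\alpha(x)|x|^2\ \text{ for all }x\in\cP'.
\]
The first two conditions define a symmetric convex set of Gaussian measure at least $1/2$, by (E) and because $\tr W$ has variance $d$. The third condition follows from the first when $\alpha(x)>3\sqrt d$. For each of the finitely many other $x$, it defines a slab of measure $e^{-\Psi(\alpha(x))}$, since $x^\tp Wx/|x|^2$ is a standard Gaussian variable. By (D), the measure of $\cK$ is at least $\frac12e^{-c_2M}$. If $c_1$ is small, this exceeds $\exp(-d^2/(8(\log d)^2))$. So by (E) there is $W\in\cK$ with
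\[
\tr W^2\ge\Big(1-\frac1{\log d}\Big)\frac{d^2}2 .
\]

Let $Q=I+\sigma W$. Since $|\sigma W|\le6\rho/\sqrt d$, the matrix $Q$ is positive definite, and
\[
\log\det Q\le\sigma\tr W-\frac{\sigma^2}2\Big(1-\frac{12\rho}{\sqrt d}\Big)\tr W^2\le-\rho^2+O(1).
\]
On the other hand, every $x\in\cP'$ satisfies $x^\tp Qx\ge|x|^2(1-\sigma\alpha(x))=1$. Hence the interior of the ellipsoid
\[
\cC\df r_0X^{-1}\{x\in\R^d:x^\tp Qx\le1\}
\]
is disjoint from $\cP$. We have $B(d^{-25})\subset\cC\subset B(d^{26})$, and
\[
\vol(\cC)=\omega_dr_0^d\,(\det Q)^{-1/2}\gg\frac MT\gg\frac d{(\log d)^5}.
\]
The Euclidean unit ball has the form $rh\cC$ with $r>0$ and $h\in\SL_d(\R)$, so the theorem follows from Corollary \ref{cor: bodies}.
\end{proof}

\begin{thebibliography}{EMSS16}

\bibitem[Ban93]{Banaszczyk} W. Banaszczyk, \emph{New bounds in some transference theorems in the geometry of numbers}, Math. Ann. \textbf{296} (1993), 625--635.

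\bibitem[Bas18]{Basalov} Yu. Basalov, \emph{On estimating the constant of simultaneous Diophantine approximation}, arXiv:1804.05385.

\bibitem[Cas55]{Cassels} J. W. S. Cassels, \emph{Simultaneous Diophantine approximation}, J. London Math. Soc. \textbf{30} (1955), 119--121.

\bibitem[Dan85]{Dani} S. G. Dani, \emph{Divergent trajectories of flows on homogeneous spaces and Diophantine approximation}, J. Reine Angew. Math. \textbf{359} (1985), 55--89.

\bibitem[Dav55]{Davenport} H. Davenport, \emph{On a theorem of Furtw\"angler}, J. London Math. Soc. \textbf{30} (1955), 186--195.

\bibitem[DM46]{DM} H. Davenport and K. Mahler, \emph{Simultaneous Diophantine approximation}, Duke Math. J. \textbf{13} (1946), 105--111.

\bibitem[DS01]{DS} K. R. Davidson and S. J. Szarek, \emph{Local operator theory, random matrices and Banach spaces}, Handbook of the geometry of Banach spaces, Vol. I, North-Holland, 2001, 317--366.

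\bibitem[EMSS16]{EMSS} M. Einsiedler, S. Mozes, N. Shah and U. Shapira, \emph{Equidistribution of primitive rational points on expanding horospheres}, Compos. Math. \textbf{152} (2016), 667--692.

\bibitem[Fur27]{Furtwangler} Ph. Furtw\"angler, \emph{\"Uber die simultane Approximation von Irrationalzahlen, I, II}, Math. Ann. \textbf{96} (1927), 169--175; \textbf{99} (1928), 71--83.

\bibitem[GGS26]{GGS} N. Gargava, M. Gr\"obner and M. Simkin, \emph{A cyclotomic gluing construction for lattice sphere packings}, arXiv:2610.12619.

\bibitem[Glu89]{Gluskin} E. D. Gluskin, \emph{Extremal properties of orthogonal parallelepipeds and their applications to the geometry of Banach spaces}, Math. USSR-Sb. \textbf{64} (1989), 85--96.

\bibitem[Ing37]{Ingham} A. E. Ingham, \emph{On the difference between consecutive primes}, Quart. J. Math. Oxford \textbf{8} (1937), 255--266.

\bibitem[KL78]{KL} G. A. Kabatiansky and V. I. Levenshtein, \emph{Bounds for packings on a sphere and in space}, Problems Inform. Transmission \textbf{14} (1978), 1--17.

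\bibitem[Kha67]{Khatri} C. G. Khatri, \emph{On certain inequalities for normal distributions and their applications to simultaneous confidence bounds}, Ann. Math. Statist. \textbf{38} (1967), 1853--1867.

\bibitem[Kla25]{Klartag} B. Klartag, \emph{Lattice packing of spheres in high dimensions using a stochastically evolving ellipsoid}, arXiv:2504.05042.

\bibitem[KT13]{KT} S. Kryzhevich and S. Tikhomirov, \emph{Partial hyperbolicity and central shadowing}, Discrete Contin. Dyn. Syst. \textbf{33} (2013), 2901--2909.

\bibitem[LM00]{LM} B. Laurent and P. Massart, \emph{Adaptive estimation of a quadratic functional by model selection}, Ann. Statist. \textbf{28} (2000), 1302--1338.

\bibitem[Mar10]{Marklof} J. Marklof, \emph{The asymptotic distribution of Frobenius numbers}, Invent. Math. \textbf{181} (2010), 179--207.

\bibitem[Now14]{Nowak} W. G. Nowak, \emph{Lower bounds for simultaneous Diophantine approximation constants}, Commun. Math. \textbf{22} (2014), 71--76.

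\bibitem[Odl90]{Odlyzko} A. M. Odlyzko, \emph{Bounds for discriminants and related estimates for class numbers, regulators and zeros of zeta functions: a survey of recent results}, S\'em. Th\'eor. Nombres Bordeaux (2) \textbf{2} (1990), 119--141.

\bibitem[Rog47]{Rogers} C. A. Rogers, \emph{Existence theorems in the geometry of numbers}, Ann. of Math. (2) \textbf{48} (1947), 994--1002.

\bibitem[SW22]{SW} U. Shapira and B. Weiss, \emph{Geometric and arithmetic aspects of approximation vectors}, arXiv:2206.05329.

\bibitem[\v Sid67]{Sidak} Z. \v Sid\'ak, \emph{Rectangular confidence regions for the means of multivariate normal distributions}, J. Amer. Statist. Assoc. \textbf{62} (1967), 626--633.

\bibitem[Sze84]{Szekeres} G. Szekeres, \emph{The $N$-dimensional approximation constant}, Bull. Austral. Math. Soc. \textbf{29} (1984), 119--125.

\bibitem[Wei48]{Weil} A. Weil, \emph{On some exponential sums}, Proc. Nat. Acad. Sci. U.S.A. \textbf{34} (1948), 204--207.

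\end{thebibliography}

\end{document}
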